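\documentclass[a4paper,11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fix}{\mathrm{Fix}}
\renewcommand{\phi}{\varphi}

\begin{document}
\sloppy

\title{Nilpotent groups acting freely on the plane have bounded derived length, and $\SL(n,\bbZ)$ does not act tamely on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

An action is \emph{free} when no non-trivial element has a fixed point, and \emph{minimal} when all its orbits are dense. By H\"older's theorem, a group acting freely on the line is abelian. The plane leaves more room: for irrational $\alpha$, the maps sending $(x,y)$ to
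$$(x+1,y),\qquad (x,y+1),\qquad (x+y,y+\alpha)$$
generate a Heisenberg group which acts freely and minimally. Le Roux proved that $\bbZ^2$ has no minimal action on the plane~\cite{LRmin}, and used the Klein bottle group to find torsion-free groups with no free action~\cite{LRklein}. We prove a planar version of H\"older's theorem for nilpotent groups. The derived series of a group $N$ is denoted by $N',N'',N^{(3)},\dots$

\begin{thmA}
Let $N$ be a nilpotent group of orientation preserving homeomorphisms of the plane. Every central element that belongs to $N^{(4)}$ has a fixed point. In particular, if $N$ acts freely or minimally, then $N^{(4)}$ is trivial.
\end{thmA}

Note that every finitely generated torsion-free nilpotent group acts faithfully on the line, hence on the plane. The known fixed point theorems for abelian and nilpotent groups~\cite{FHP,Ribon} concern $C^1$ actions with a bounded orbit. Ghys's theorem that nilpotent groups acting on the sphere are metabelian~\cite{Ghys} concerns real analytic actions. Theorem~A needs neither regularity nor recurrence.

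A second motivation is the topological form of Zimmer's conjecture. It predicts that, for $n\geq 4$, a finite index subgroup of $\SL(n,\bbZ)$ has only finite actions by homeomorphisms on a closed surface. We prove this for $n\geq5$ when the fixed point sets are tame, and we allow punctures.

\begin{thmB}
Let $\Gamma$ be a finite index subgroup of $\SL(n,\bbZ)$, $n\geq5$, acting by homeomorphisms on a closed orientable surface with finitely many points (possibly none) removed. Assume that the fixed point set of each unipotent element of $\Gamma$ has finitely many connected components. Then the action factors through a finite group. In particular $\Gamma$ does not act freely on the plane.
\end{thmB}

The one-dimensional statement is due to Witte~\cite{Witte}. On closed surfaces the conjecture was studied for real analytic actions~\cite{Ghys,FS} and for area preserving diffeomorphisms~\cite{FH}, and it is now known for $C^2$ and $C^1$ actions~\cite{BFH,BDZ}. Those proofs use derivatives. In Theorem~B there is no derivative and no invariant measure, and the surface may be open.

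We fall short of the expected statements in two respects. We do not remove the finiteness assumption from Theorem~B. And we do not know the best bound for the derived length in Theorem~A, which lies between two and four.

Both proofs consist in finding an invariant domain on which a central element is a translation. This domain cannot always be the whole plane, even for transitive actions. The next theorem answers the question raised in~\cite{LRmin}.

\begin{thmC}
There is a free action of $\bbZ^2$ on the plane, with a dense orbit, in which no element is conjugate to a translation.
\end{thmC}

\subsection*{Sketch of the proof}

Let $c$ be a central element with no fixed point. To each couple of points we attach an integer $I(x,z)$, which compares the future of $x$ with the past of $z$. It is a relative of Le Roux's index between two orbits~\cite{LRindex}, and of the cyclic order on half-orbits in Handel's theory~\cite{Handel,Bavard}. The sets $\{z,\ I(x,z)\geq0\}$ turn out to be nested. So the group acts on a totally ordered set, and each invariant cut of this set gives an action on a tree. From a fixed edge we get a domain, invariant under the derived subgroup, on which $I\geq0$. We repeat this inside the domain with the opposite sign, and reach a domain on which $I=0$. There $c$ is a translation, and a prime end argument in the quotient annulus gives a contradiction.

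For Theorem~B we choose, as in Witte's argument on the line, an elementary matrix $c$ for which a component of the complement of $\Fix(c)$ is as large as possible. A large part of the centralizer of $c$ preserves this component, and we work in its universal cover.

\section{Background material}

Until Section~5, all homeomorphisms preserve the orientation. A \emph{domain} is an open set homeomorphic to the plane.

\subsection*{Brouwer homeomorphisms}

Let $c$ be a homeomorphism of the plane without fixed point, that is, a \emph{Brouwer homeomorphism}. Call a set \emph{free} if $c$ moves it off itself. We use the following classical facts (see~\cite{Guillou,LRmin}).
\begin{itemize}
\item Every orbit tends to infinity in both directions, and a free disk is disjoint from all its iterates.
\item Every point $x$ is joined to $c(x)$ by an arc which is disjoint from its image under $c^m$ for all $m\geq2$.
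\item If $c$ is not conjugate to a translation, there are points $w_k$ and integers $m_k\to+\infty$ such that both $(w_k)$ and $(c^{m_k}(w_k))$ converge.
\end{itemize}
We also need two deeper results.

\begin{thm*}[Le Calvez, \cite{LC}]
There is a topological foliation of the plane such that every leaf $\phi$ is a properly embedded line separating $c^{-1}(\phi)$ from $c(\phi)$.
\end{thm*}

The side of $\phi$ containing $c(\phi)$ is its \emph{future}, and the other side is its \emph{past}. A \emph{transverse path} crosses the leaves from past to future, so it meets each leaf at most once. Every point is joined to its image by a transverse path. By concatenation each point $w$ has a \emph{trajectory}, a transverse path which passes through $c^j(w)$ at time $j$.

\begin{thm*}[Handel, \cite{Handel}; see also \cite{LRindex,Bavard}]
Let $O$ be a finite union of orbits, and endow $\bbR^2\setminus O$ with a complete hyperbolic metric of the first kind. In each of these orbits one can choose a point $x$, and geodesic arcs $\alpha_j$ from $c^j(x)$ to $c^{j+1}(x)$, $j\geq0$, so that:
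\begin{itemize}
\item $c(\alpha_j)$ is homotopic to $\alpha_{j+1}$ relative to $O$;
\item the unions $\bigcup_j\alpha_j$, one for each orbit, are pairwise disjoint properly embedded rays.
\end{itemize}
\end{thm*}

\subsection*{Nilpotent groups}

A finitely generated nilpotent group acting on a tree without inversion either fixes a vertex or acts by translations on a line~\cite[I.6.5]{Serre}. In both cases its derived subgroup fixes a vertex.

The next lemma says that the derived subgroup is never cofinal. It is close in spirit to the arguments of Bieri and Strebel~\cite{BS}.

\begin{lemma}\label{lem.cofinal}
Let $H$ be a finitely generated nilpotent group, and $\preceq$ a preorder on its non-empty finite subsets. Assume that $\preceq$ extends inclusion, is invariant under left translations, and that $E_1\preceq E$ and $E_2\preceq E$ imply $E_1\cup E_2\preceq E$. If every element of $H$ is below some finite subset of $H'$, then all the elements of $H$ are below a single finite set.
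\end{lemma}

\begin{proof}
We use induction on the nilpotency class. The abelian case is trivial. Let $Z\subset H'$ be the last non-trivial term of the lower central series. Consider the relation ``$E_1\preceq E_2Y$ for some finite $Y\subset Z$''. Since $Z$ is central, it defines a preorder on the finite subsets of $H/Z$, which satisfies the assumptions.

Let $S$ be a finite symmetric generating set containing $1$. By induction there are an integer $a$ and a finite set $Y\subset Z$ with $S^{a+1}\preceq S^aY$. It follows that $S^{a+r}\preceq S^aY^r$ for every $r$. The group $Z$ is generated by commutators satisfying $[u,v]^{pq}=[u^p,v^q]$, so the elements of $Y^r$ have length $O(\sqrt r)$. Hence $S^{a+r}\preceq S^{a+r-1}$ for some $r$. Multiplying on the left by powers of $S$, we get $S^j\preceq S^{a+r-1}$ for every $j$.
\end{proof}

This settles the case of a translation. The use of prime ends to control the Euler class of a planar action comes from Calegari~\cite{Calegari}.

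\begin{lemma}\label{lem.translation}
Let $H$ be a finitely generated nilpotent group acting on the plane, and $c$ a central element acting as a conjugate of a translation. Then $c\notin H''$.
\end{lemma}

\begin{proof}
The group $H$ acts on the annulus $\bbR^2/c$ and preserves its ends. Add one end $o$ to get a plane $\Pi$, and let $K$ be a closed disk with $o$ in its interior. To \emph{fill} a set is to add to it the bounded components of its complement. Let $W$ be the union, over all finite $E\subset H'$, of the sets obtained by filling $E\cdot\mathrm{Int}K$. This is an $H'$-invariant domain.

Assume that $W=\Pi$. Write $E_1\preceq E_2$ if $E_1K$ lies in the filling of $E_2K$. Lemma~\ref{lem.cofinal} applies and shows that $HK$ is bounded. Then $W$ is bounded, which is absurd.

Thus $W\neq\Pi$, and $H'$ acts on the circle of prime ends of $W$. Its action on the universal cover of $W\setminus\{o\}$, which is a subset of $\bbR^2$, extends to the line covering this circle. On this line $c$ is the unit translation. Since $H'$ is amenable, the translation number is a homomorphism on $H'$. It vanishes on $H''$ and not at $c$.
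\end{proof}

\section{An index for couples of points}

Let $c$ be a Brouwer homeomorphism, and $\beta$ a path from $x$ to $z$. For large $m$, the map
$$(s,t)\mapsto c^m(\beta(s))-\beta(t)$$
does not vanish on the boundary of the triangle $0\leq s\leq t\leq1$. Denote its degree on this boundary by $I_m(x,z)$. Two choices of $\beta$ are homotopic, so they give the same value for all large $m$.

Similarly, let $\beta$ go from $x$ to $x'$ and $\delta$ from $z$ to $z'$. For large $m$ the algebraic intersection number
$$i_m(x,x';z,z')=c^m(\beta)\cdot\delta$$
is defined and independent of the paths. With a suitable sign convention we have, for large $m$,
\begin{equation}\label{eq.second}
I_m(x,z)-I_m(x',z)-I_m(x,z')+I_m(x',z')=i_m(x,x';z,z').
\end{equation}
Indeed, measure angles in turns, and let $\theta(u)$ be a continuous argument of $c^m(u)-u$. On a large disk, let $a_x(u)$ and $b_z(u)$ be the continuous arguments of $c^m(x)-u$ and $c^m(u)-z$ such that $a_x(x)=\theta(x)$ and $b_z(z)=\theta(z)$. Then $I_m(x,z)=a_x(z)-b_z(x)$. So the left side of~\eqref{eq.second} is, up to sign, the degree of $c^m(\beta(s))-\delta(t)$ on the boundary of the square.

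\begin{lemma}\label{lem.index}
The sequences $I_m(x,z)$ and $i_m(x,x';z,z')$ are eventually constant. Their limits $I$ and $i$ have the following properties.
\begin{enumerate}
\item $I(g(x),g(z))=I(x,z)$ whenever $g$ commutes with $c$.
\item $I(x,z)$ depends only on the orbits of $x$ and $z$, and vanishes when $x$ and $z$ lie in a common free disk.
\item $i$ takes its values in $\{-1,0,1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Handel's theorem to the orbits of $x,x',z,z'$. The far iterates of some arc from $x$ to $c(x)$ are homotopic, relative to these orbits, to arcs that miss $\delta$. Thus $i_m(x,c(x);z,z')=0$ for large $m$, and the same holds for $x'$. By additivity, for large $m$,
$$i_{m+1}(x,x';z,z')=i_m(c(x),c(x');z,z')=i_m(x,x';z,z').$$
So $i$ exists, and does not change when $x$ or $x'$ moves along its orbit.

To prove (3), we may assume that $x$ and $x'$ are the origins of two distinct rays $\bigcup\alpha_j$ and $\bigcup\alpha'_j$. Choose for $\beta$ a simple arc whose interior avoids the rays and the four orbits. The geodesic representative of $c^m(\beta)$, together with the arcs $\alpha_j,\alpha'_j$ for $j\geq m$, forms a properly embedded line. For large $m$ these arcs miss $\delta$. Hence $i$ is the intersection number of $\delta$ with a line, which proves (3).

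If $c^m(\beta)\cap\beta=\emptyset$, then $I_m$ vanishes at the endpoints of $\beta$. Join $x$ to $z$ by a sequence $x=x_0,\dots,x_r=z$ in which consecutive points share a free disk. By~\eqref{eq.second},
\begin{equation}\label{eq.chain}
I_m(x,z)=\sum_j i_m(x_j,x_{j+1};z,x_{j+1}),
\end{equation}
so $I$ exists. The degree of a loop of couples of distinct points is invariant under orientation preserving homeomorphisms, whence (1). Finally $I(c(x),x)=0$, so~\eqref{eq.second} gives $I(c(x),z)=I(x,z)$. Together with (1) for $g=c$, this gives (2).
\end{proof}

Formula~\eqref{eq.chain} expresses $I$ through intersection numbers. So the index of the restriction of $c$ to an invariant domain is the restriction of $I$. Reversing the orientation of the plane changes the sign of $I$. Replacing $c$ by $c^{-1}$ exchanges the two variables, up to sign.

The function $I$ is not continuous, but it satisfies a maximum principle.

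\begin{lemma}\label{lem.maximum}
Let $\Delta$ be a free closed disk, $y$ a point of $\Delta$, and $x$ any point. There is $z\in\partial\Delta$ such that $I(x,z)=I(x,y)$. The same holds with the variables exchanged.
\end{lemma}

\begin{proof}
By symmetry it is enough to prove the first statement. Let $D\supset\Delta$ be a free open disk, and $\Omega$ the union of its iterates. Follow a path from $x$ to $D$ until it reaches the closure of $\Omega$, at a point $x^*$. Either this piece of path is constant, or its iterates miss $D$. So $I(x,\cdot)-I(x^*,\cdot)$ is constant on $D$, and we may assume that $x=x^*$.

Choose a free open disk $D_x$ around $x$, and a simple arc $\sigma\subset D_x$ from $x$ to a point $x_1\in\Omega$. Then $I(x_1,\cdot)$ vanishes on $D$, and $I(x,\cdot)$ vanishes on all the iterates of $D_x$.

For large $m$, the arc $c^m(\sigma)$ avoids $y$ and has its endpoints outside $\Delta$. For $z\in\Delta\setminus c^m(\sigma)$ put
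$$f_m(z)=I(x,y)+c^m(\sigma)\cdot\delta_z,$$
where $\delta_z$ is a path in $\Delta$ from $z$ to $y$. The function $f_m$ is locally constant. By~\eqref{eq.second}, for each $z\in\Delta$ we have $f_m(z)=I(x,z)$ when $m$ is large.

If $c^m(\sigma)$ misses $\partial\Delta$ for infinitely many $m$, then it misses $\Delta$ for those $m$, and $I(x,\cdot)$ is constant on $\Delta$. Otherwise $I(x,\cdot)$ vanishes somewhere on $\partial\Delta$, and only the case $I(x,y)\neq0$ remains.

Let $N_m$ be the component of $\Delta\setminus c^m(\sigma)$ containing $y$. It meets $\partial\Delta$, since an arc does not separate the plane. Fix a large $k$. For $m>k$ the open set $c^k(D_x)$ misses $c^m(\sigma)$. By compactness, $f_m$ therefore vanishes on a neighbourhood of $c^k(\sigma)\cap\Delta$ in $\Delta$ when $m$ is large. Since $f_m\neq0$ on $N_m$, the closure of $N_m$ is then contained in $N_k$. So some subsequence of $(N_m)$ has a common point $z\in\partial\Delta$, and $I(x,z)=I(x,y)$.
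\end{proof}

\begin{lemma}\label{lem.vanishing}
If $I$ vanishes identically, then $c$ is conjugate to a translation.
\end{lemma}

\begin{proof}
Assume that $c$ is not conjugate to a translation, and choose $w_k\to x_0$ with $c^{m_k}(w_k)\to y_0$ and $m_k\to+\infty$. We will find $x,y$ such that $i(x,y;x,y)\neq0$. Take a foliation given by Le Calvez's theorem, and let $\phi(u)$ be the leaf through $u$.

Put $\phi_0=\phi(c^{-2}(x_0))$ and $\phi_1=\phi(c^2(y_0))$. For large $k$, the trajectory of $w_k$ crosses $\phi_0$ before time $-1$ and $\phi_1$ after time $m_k+1$. Fix a transverse path $\gamma$ from $\phi_0$ to $\phi_1$. The leaves that these trajectories cross between $\phi_0$ and $\phi_1$ separate $\phi_0$ from $\phi_1$, so they meet $\gamma$.

The path $\gamma$ cuts the closed strip $R$ bounded by $\phi_0$ and $\phi_1$ into a left half and a right half. Extend it to a crosscut of the strip bounded by $\phi_0$ and $c(\phi_1)$, which contains $c(R)$. A small connected neighbourhood of the left end of $R$ has an image that misses this crosscut and contains the left end of $c(\phi_1)$. The same holds on the right. So there is a compact set $B$, containing $\gamma$, $x_0$ and $y_0$ in its interior, with the following property: if $u\in R\setminus B$ and $c(u)\in R$, then $u$ and $c(u)$ lie in the same half.

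Since $B$ is covered by finitely many free disks, the number of visits of an orbit to $B$ is bounded. Thus the orbit of $w_k$ has consecutive visits at times $a_k<b_k$ in $[0,m_k]$, with $b_k-a_k\to\infty$. Between these times it stays in one half. After extraction we may assume that it is always the left half, and that $c^{a_k}(w_k)\to x$ and $c^{b_k}(w_k)\to y$.

Let $h=c^m$ with $m$ large. The points $h(x)$ and $h^{-1}(y)$ lie in the left half, and not on $\gamma$. The leaves through $x$, $h(x)$, $h^{-1}(y)$, $y$ are crossed in this order by the trajectory of $w_k$ for large $k$, hence also by $\gamma$. Let $\beta$ be the path that goes from $x$ to $\gamma$ along $\phi(x)$, follows $\gamma$, and goes to $y$ along $\phi(y)$. It does not depend on $m$.

Each of the four lines
$$\phi(x),\qquad \phi(h(x)),\qquad h\big(\phi(h^{-1}(y))\big),\qquad h(\phi(y))$$
lies in the future of the previous one. Let $s_1,r_1,s_2,r_2$ be their left half-lines, starting from $x$, $h(x)$, $y$, $h(y)$ respectively. These rays are disjoint, and reach infinity in this cyclic order. The rays $r_1,r_2$ miss $\beta$, and the rays $s_1,s_2$ miss $h(\beta)$. Hence the proper paths $r_1^{-1}h(\beta)r_2$ and $s_1^{-1}\beta s_2$ have linked ends, and meet only in $h(\beta)\cap\beta$. This gives $h(\beta)\cdot\beta=\pm1$.
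\end{proof}

\section{The nilpotent case}

Let us call a group $H$ \emph{admissible} if $H'$ is finitely generated and the following two conditions hold.
\begin{itemize}
\item[(a)] Whenever $H$ acts on a tree without inversion, $H'$ fixes a vertex.
\item[(b)] Whenever $H$ acts by increasing maps on a complete totally ordered set, with $s$ fixed and $q<s$, the supremum of the orbit $H'q$ is less than $s$.
\end{itemize}

Finitely generated nilpotent groups are admissible. We have already seen (a). For (b), write $E_1\preceq E_2$ if $\max E_1q\leq\max E_2q$. If $\sup H'q=s$, then Lemma~\ref{lem.cofinal} applies and bounds $Hq$ by an element less than $s$, a contradiction.

\begin{lemma}\label{lem.half}
Let an admissible group $H$ act on the plane, and let $c\in H'$ be a central element of $H$ acting as a Brouwer homeomorphism. Then $H'$ preserves a domain $V$ such that $I\geq0$ on $V\times V$.
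\end{lemma}

\begin{proof}
Put $Z(x)=\{z,\ I(x,z)\geq0\}$. These sets are totally ordered by inclusion. Indeed, points $z\in Z(x)\setminus Z(x')$ and $z'\in Z(x')\setminus Z(x)$ would give $i(x,x';z,z')\geq2$. Call \emph{cut} any intersection of sets $Z(x)$, including the whole plane. The cuts form a complete totally ordered set, on which $H$ acts.

For a non-empty open set $D$, let $A(D)$ be the smallest cut containing $D$, and let $W(D)=\bigcap_{x\in D}Z(x)$. If $D$ is a free disk then $A(D)\leq W(D)$. Let $\mathcal K$ be the family of non-empty open sets $D$ such that $H'D$ is connected. It is $H$-invariant, so the cut
$$s=\sup_{D\in\mathcal K}W(D)$$
is fixed by $H$.

We will use the \emph{nerve} of a covering of the plane by two open sets. Its vertices are the components of the two sets, and its edges are the components of their intersection. It is a tree, because the plane is connected and simply connected.

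\medskip
\emph{Step 1.} Suppose the cuts are split into an $H$-invariant lower part $X$ and an upper part $Y$. We claim that some $D\in\mathcal K$ satisfies $A(D)\in X$ or $W(D)\in Y$.

Let $U_X$ be the union of the open sets with $A\in X$, and $U^Y$ the union of those with $W\in Y$. Each free open disk lies in one of them, so they cover the plane. By (a), $H'$ preserves a component $P$ of one of them. Choose a connected open set $D$, relatively compact in $P$, which meets its images under a finite set of generators of $H'$. Then $D\in\mathcal K$. Moreover $D$ is covered by finitely many open sets with $A\in X$, or by finitely many with $W\in Y$. The claim follows.

\medskip
\emph{Step 2.} We look for an $H'$-invariant cut $p$, and for $D^-,D^+\in\mathcal K$, such that
$$A(D^-)\leq p\leq W(D^+).$$
Apply Step 1 with $Y=\{q,\ q>s\}$. By definition of $s$, we get some $D^-\in\mathcal K$ with $A(D^-)\leq s$. Now apply it with $Y=\{q,\ q\geq s\}$. If we get $D^+\in\mathcal K$ with $W(D^+)\geq s$, we take $p=s$. Otherwise we get a new $D^-\in\mathcal K$ with $A(D^-)<s$, and we let $p$ be the supremum of the $H'$-orbit of $A(D^-)$. By (b) we have $p<s$, so $D^+$ exists by definition of $s$.

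\medskip
\emph{Step 3.} Let $U$ be the interior of $p$, and $U^*$ the interior of $p^*=\{x,\ p\subset Z(x)\}$. A free open disk $D$ lies in $U$ if $W(D)\leq p$, and in $U^*$ otherwise. So $U$ and $U^*$ form an $H'$-invariant covering of the plane. The connected invariant sets $H'D^-\subset U$ and $H'D^+\subset U^*$ give two distinct fixed vertices in its nerve. Hence $H'$ fixes an edge, that is, a component $V$ of $U\cap U^*$. For $x,z\in V$ we have $z\in p\subset Z(x)$, so $I(x,z)\geq0$.

It remains to see that $V$ is simply connected. If not, its complement has a compact component $K$, and $K$ does not separate the plane. Since $V$ is $c$-invariant, $c(K)$ is also a component of the complement. It differs from $K$ because $c$ has no bounded orbit. So $K$ is free, and it lies inside a free closed disk $\Delta$ whose boundary is in $V$. By Lemma~\ref{lem.maximum}, $\Delta\subset p\cap p^*$. Hence $\Delta\subset V$, a contradiction.
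\end{proof}

We deduce an equivariant form of the plane translation theorem.

\begin{prop}\label{prop.domain}
Let $H$ be a group acting on the plane, with $H$ and $H'$ admissible. Let $c\in H''$ be a central element of $H$ acting as a Brouwer homeomorphism. Then $H''$ preserves a domain on which $c$ is conjugate to a translation.
\end{prop}

\begin{proof}
Lemma~\ref{lem.half} gives an $H'$-invariant domain $V_1$ on which $I\geq0$. Apply it again to the action of $H'$ on $V_1$, with the opposite orientation. We get an $H''$-invariant domain $V_2\subset V_1$ on which $I\leq0$. Thus $I$ vanishes on $V_2\times V_2$, and Lemma~\ref{lem.vanishing} applies.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $c\in N^{(4)}$ be central and without fixed point. Only finitely many elements are needed to express $c$, so we may assume that $N$ is finitely generated. By Proposition~\ref{prop.domain}, $N''$ preserves a domain on which $c$ is conjugate to a translation. Lemma~\ref{lem.translation} gives $c\notin(N'')''=N^{(4)}$, a contradiction.

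If $N^{(4)}$ is non-trivial, it contains a non-trivial central element, because $N$ is nilpotent. The fixed point set of this element is non-empty, closed, invariant, and different from the plane. So the action is neither free nor minimal.
\end{proof}

\section{The arithmetic case}

Fix $n\geq5$, and let $e_{ij}$ be the elementary matrices. Let $L_n\subset\SL(n,\bbZ)$ be the group of matrices having the same first column and the same last row as the identity. It is the semi-direct product of $\SL(n-2,\bbZ)$ with a Heisenberg group, and $e_{1n}$ is central in it. Let $L$ be a finite index subgroup of $L_n$, and $\Lambda=L\cap\SL(n-2,\bbZ)$. We use the following facts.
\begin{enumerate}
\item The normal closure in $L$ of a finite index subgroup of $\Lambda$ has finite index. This follows from the relations $[e_{ij}^a,e_{jl}^b]=e_{il}^{ab}$.
\item $L$ has Kazhdan's property (T). Hence it is finitely generated, has finite abelianization, and fixes a vertex in every action on a tree without inversion (see~\cite{BHV}).
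\item A normal subgroup of $\Lambda$ is finite or has finite index~\cite{Margulis}. No central extension of a finite index subgroup of $\Lambda$ is left orderable~\cite{Witte}.
\item Every homomorphism from $\Lambda$ to the mapping class group of a surface of finite type has finite image~\cite{FM}. By (1), the same holds for $L$.
\item For $m\geq3$ and $k\geq1$, the matrices $e_{ij}^k$ generate a finite index subgroup of $\SL(m,\bbZ)$~\cite{Tits}.
\end{enumerate}

Let $\mathcal L$ be the class of central extensions of finite index subgroups of $L_n$ by finitely generated abelian groups. By (2), if $H$ is in $\mathcal L$ then so is $H'$.

\begin{lemma}\label{lem.admissible}
Every $H\in\mathcal L$ is admissible. Moreover, whenever $H$ acts by increasing maps on a totally ordered set, $H'$ acts trivially.
\end{lemma}

\begin{proof}
Write $H/C=L$ with $C$ central. Let $H$ act on a tree. If $C$ fixes a vertex, then $L$ acts on the subtree fixed by $C$, and fixes a vertex by (2). Otherwise some element of $C$ has an axis, on which $H$ acts by translations. This proves (a).

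Let $H$ act on a totally ordered set. Denote by $\bar H$ and $\bar C$ the images of $H$ and $C$; the group $\bar H$ is left orderable. By (3) the image of $\Lambda$ in $\bar H/\bar C$ is finite, so $\bar H/\bar C$ is finite by (1). A torsion-free group whose centre has finite index is abelian, by Schur's theorem. So $H'$ acts trivially, and (b) follows.
\end{proof}

\begin{lemma}\label{lem.lattice}
Let $H\in\mathcal L$ act on the plane, preserving the orientation. Then some element of $H'$ lying over a positive power of $e_{1n}$ has a fixed point.
\end{lemma}

\begin{proof}
Let $N\subset H''$ be the subgroup of elements lying over unipotent upper triangular matrices. It is finitely generated and nilpotent, and it projects onto a finite index subgroup of the group of these matrices. Since $n\geq5$, we have $e_{1n}=[e_{13},e_{3n}]$, and both $e_{13}$ and $e_{3n}$ are commutators of such matrices. So $N''$ contains an element $c$ lying over a positive power of $e_{1n}$.

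The map $h\mapsto[c,h]$ induces a homomorphism from $L$ to $C$. Replacing $c$ by a power, we may assume that it is trivial, since $L$ has finite abelianization. Thus $c$ is central in $H$. If $c$ had no fixed point, Proposition~\ref{prop.domain} would give an $N$-invariant domain on which $c$ is conjugate to a translation. This contradicts Lemma~\ref{lem.translation}.
\end{proof}

We also need the following observation.

\begin{lemma}\label{lem.ends}
Let $c$ be an orientation preserving homeomorphism of a closed surface $S$, and $U$ a component of $S\setminus\Fix(c)$ of finite type. Then $c$ preserves $U$, and fixes each puncture and each prime end of $U$.
\end{lemma}

\begin{proof}
The invariance of $U$ is the theorem of Brown and Kister~\cite{BK}. Punctures are isolated fixed points of $c$. Suppose that some prime end is moved. Near it, choose a very short crosscut $\sigma$, with distinct endpoints, which cuts off a region disjoint from its image. The arcs $\sigma$ and $c(\sigma)$ have the same origin and the same extremity, and together they bound a small disk in $S$.

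The rest of $U$, once the two regions are removed, is connected. It lies on the same side of $\sigma$ as of $c(\sigma)$, say on their right, because $c$ preserves the orientation. But the right of one arc is inside the small disk, and the right of the other is outside. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
The action extends to the closed surface $S$ obtained by filling the punctures, and the assumption on fixed point sets still holds. Passing to a finite index subgroup, we may assume that $\Gamma$ preserves the orientation and acts trivially on $H_1(S,\bbZ/3\bbZ)$.

Choose $k$ such that all the matrices $u_{ij}=e_{ij}^k$ belong to $\Gamma$. Replacing $k$ by a multiple, we may assume that each $u_{ij}$ either has at least three fixed points, or fixes all its periodic points. By (5) it is enough to show that every $u_{ij}$ acts trivially. Assume that some point $x$ is moved by one of them.

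For each $u_{ij}$ that moves $x$, consider the component of $S\setminus\Fix(u_{ij})$ containing $x$. Let $U$ be maximal for inclusion among these finitely many sets. After permuting the coordinates, it corresponds to $c=u_{1n}$.

Let $v$ be one of the $u_{ij}$ that commute with $c$. If $v(U)\neq U$, then $v(U)$ is disjoint from $U$, so $U$ lies in a component of $S\setminus\Fix(v)$. This component is $v$-invariant by~\cite{BK}, hence strictly larger than $U$, which is impossible. So $U$ is invariant under all the $u_{ij}$ with $i\neq n$ and $j\neq1$. By (5) they generate a finite index subgroup of $L_n$.

Since $\Fix(c)$ has finitely many components, $U$ has finite type. It is not a sphere, as $c$ has no fixed point in $U$. By (4), some finite index subgroup $L$ of $L_n$ acts on $U$ by homeomorphisms isotopic to the identity. Let $H$ be the group of pairs $(g,\tilde g)$, where $g\in L$ and $\tilde g$ is a lift of $g$ to the universal cover of $U$ commuting with the deck transformations. It is a central extension of $L$ by the centre of $\pi_1(U)$, and it acts on a plane.

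By Lemma~\ref{lem.lattice}, $H'$ contains a lift $\hat c$ of some power $c^m$, $m\geq1$, which has a fixed point. On the other hand every lift of $c$ is a Brouwer homeomorphism, so its powers have no fixed point. We reach a contradiction in each of the following cases, which cover all the possibilities.

\medskip
\emph{$U$ is a disk.} Then $\hat c=c^m$ is a power of a Brouwer homeomorphism.

\emph{$U$ is a torus, or an annulus whose two ends are punctures.} Then $c$ has at most two fixed points in $S$. By the choice of $k$ it has no periodic point in $U$, whereas $c^m$ has a fixed point there.

\emph{$U$ is an annulus with a circle of prime ends.} By Lemma~\ref{lem.admissible}, $\hat c$ is the identity on the line covering this circle. By Lemma~\ref{lem.ends}, so is some lift of $c$. Hence $\hat c$ is the $m$-th power of this lift.

\emph{$U$ has negative Euler characteristic.} The mapping class of $c$ on $U$ has finite order, and fixes the ends by Lemma~\ref{lem.ends}. Represent it by a periodic map of the closed surface $\hat U$ obtained by adding the ends. The kernel of $H_1(U,\bbZ/3\bbZ)\to H_1(S,\bbZ/3\bbZ)$ lies in the radical of the intersection form, so this map acts trivially on $H_1(\hat U,\bbZ/3\bbZ)$. It also fixes at least three points if $\hat U$ is a sphere, and at least one if $\hat U$ is a torus. By Serre's lemma on periodic maps, it is the identity. So $c$ has a lift commuting with the deck transformations, and $\hat c$ is its $m$-th power.
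\end{proof}

\section{A transitive action without translations}

\begin{proof}[Proof of Theorem C]
Besicovitch~\cite{Besicovitch} found an irrational number $\alpha$ and a continuous function $\psi$ on $\bbR/\bbZ$ such that $(t,s)\mapsto(t+\alpha,s+\psi(t))$ has a dense orbit in the annulus. Lifting it, we get an action of $\bbZ^2$ on $\bbR^2$, with a dense orbit, of the form
$$g(t,s)=(t+\tau(g),\,s+\psi_g(t)).$$
Here $\tau:\bbZ^2\to\bbR$ is an injective homomorphism and each $\psi_g$ is bounded. We will add some half-lines at infinity.

Put $u(s)=\log\log s$ for $s\geq3$. For $h\in\bbZ^2$ and each sign, consider the strip $B_h^\pm$ parametrized by
$$(\theta,s)\mapsto\Big(\tau(h)\mp u(s)+\frac\theta s,\ s\Big),\qquad |\theta|<1,\quad s>3.$$
Attach to this strip the boundary interval $\{|\theta|<1,\ s=\infty\}$. Any two strips are disjoint for $s$ large, so we obtain a Hausdorff surface with boundary, whose interior is $\bbR^2$. Fold each boundary interval onto a half-line by identifying $\theta$ with $-\theta$. The result is a surface $\Pi$ without boundary. Folding does not change the homotopy type, so $\Pi$ is contractible. Hence it is homeomorphic to the plane.

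If $s'=s+O(1)$, then $s'/s\to1$ and $u(s')-u(s)=o(1/s)$. Therefore $g$ sends the point $(\theta,s)$ of $B_h^\pm$, for large $s$, to a point $(\theta+o(1),s+O(1))$ of $B_{g+h}^\pm$. So the action extends continuously to $\Pi$. It permutes the added half-lines freely, and $\bbR^2$ is dense in $\Pi$. Thus the extended action is free and has a dense orbit.

The curves $\gamma_\pm(s)=(\mp u(s),s)$, $s\geq3$, converge to the origins of two of the half-lines. So they lie in a compact set $K\subset\Pi$. Let $g$ be such that $\tau(g)>0$, and let $C$ be a bound for $|\psi_g|$. We have
$$g^j(\gamma_+(s))=(j\tau(g)-u(s),\,s'),\qquad |s'-s|\leq Cj,$$
where $s'$ depends continuously on $s$. Consider the function $j\tau(g)-u(s)-u(s')$ for $s\geq3+Cj$. For large $j$ it is positive at $s=3+Cj$, and it tends to $-\infty$ as $s\to\infty$. At a point where it vanishes, $g^j(\gamma_+(s))=\gamma_-(s')$.

Hence $g^j(K)$ meets $K$ for all large $j$, and neither $g$ nor its inverse is conjugate to a translation. This covers every non-trivial element of $\bbZ^2$.
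\end{proof}

\end{document}
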